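\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\RR{{\mathbb R}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\WF{\operatorname{WF}}
\def\WFA{\operatorname{WF}_{\!A}}

\begin{document}
\title{The Hawking temperature of interacting fields\\ from regularity at the horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kay and Wald proved that a stationary Hadamard state of a linear field has the Hawking temperature on the observables determined by a bifurcate Killing horizon. We prove thermality for interacting scalar fields, using no field equation and imposing a wave front set condition only on the two-point function. On every analytic spacetime with such a horizon, the analytic microlocal spectrum condition forces the Killing flow to be the modular group of the whole exterior region. For de Sitter invariant states the smooth condition is already sufficient, and it is also necessary. On a general spacetime the smooth condition gives thermality to infinite order at the horizon, and an example shows that it need not give thermality elsewhere. We deduce non-existence theorems for interacting fields on the Kerr and Schwarzschild--de Sitter spacetimes, and we prove the conjecture of Kay and Lupo on a Kruskal black hole in a box.
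\end{abstract}

\section{Introduction}

A bifurcate Killing horizon separates two wedge-like regions $R$ and $L$, each invariant under a one-parameter group of isometries. The Rindler wedges, the static patches of de Sitter space and the exteriors of eternal black holes are the main examples. A basic expectation of Quantum Field Theory is that a stationary state which is regular across the horizon must be thermal in $R$, at the {\bf Hawking temperature} $\kappa/2\pi$ fixed by the surface gravity $\kappa$, whatever the interaction \cite{GP,GH}. In modular terms this is the {\bf Bisognano--Wichmann property}
\begin{equation}\label{eq:BW}
\Delta_R^{it}=U(-2\pi t/\kappa),
\end{equation}
where $U$ implements the Killing flow and $\Delta_R$ is the modular operator of the observables in $R$. For Wightman fields in Minkowski space, \eqref{eq:BW} follows from positivity of the energy \cite{BW}. A curved spacetime has in general no translations, and positivity of the energy survives only as a condition on short distance singularities.

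For \emph{linear} fields such a condition is enough. Kay and Wald \cite{KW} showed that a stationary quasifree Hadamard state is thermal on the subalgebra determined by horizon data. They also obtained non-existence theorems for the Kerr and Schwarzschild--de Sitter spacetimes. Their argument restricts the field to the horizon and uses the linear field equation. Kay and Lupo \cite{KL} conjectured a further non-existence theorem, for a Kruskal black hole with a reflecting wall in one exterior, and proved an analogue in $1+1$ dimensions.

For \emph{interacting} fields, the results known to us start from global assumptions. Sewell \cite{Se} assumes that the field restricts to the horizon and has positive energy for translations along it; algebraic versions are in \cite{SuV,GLRV}. In \cite{HNS,BB} the state is assumed to be thermal and the value of the temperature is then derived. On de Sitter space, Bros, Epstein and Moschella \cite{BEM} obtain thermality from analyticity of all $n$-point functions in global complex domains. Scaling arguments such as \cite{MP} are local, but they concern the leading term of the two-point function. The problem we address is whether stationarity and local regularity alone imply \eqref{eq:BW}. We express regularity by the microlocal spectrum condition \cite{Ra,BFK,SVW}, for the two-point function only. For tempered scalar fields the answer is as follows.
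\begin{itemize}
\item On any analytic spacetime, the analytic condition implies \eqref{eq:BW} for all polynomials in the fields in all of $R$ (Theorem \ref{thm:an}).
\item For de Sitter invariant states, the smooth condition is equivalent to \eqref{eq:BW} (Theorem \ref{thm:dS}).
\item On any smooth spacetime, the smooth condition implies that the failure of \eqref{eq:BW} vanishes to infinite order at the horizon (Theorem \ref{thm:sm}). It need not vanish identically (Remark \ref{rmk:shell}).
\end{itemize}

Our method comes from Morinelli's algebraic approach to the Bisognano--Wichmann property in Minkowski space \cite{Mo}. He studies the quotient $Z(t)$ of the two sides of \eqref{eq:BW} at the level of standard subspaces. It is a unitary group commuting with the flow, and under his modularity condition a transformation exchanging the two wedges forces it to be trivial. The proof uses positive energy translations, and the recent general theorem of \cite{MNO} also needs a positivity condition which excludes de Sitter space.

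We keep the two main features of that approach. The failure of \eqref{eq:BW} is encoded in a single complex linear operator $D$ commuting with the flow, and $D$ is controlled by a map exchanging $R$ and $L$. Here this map is just a coordinate reflection near the bifurcation surface, and it need not be a symmetry. Proposition \ref{prop:id} computes $D$ in terms of the difference between this reflection and a boost of rapidity $i\pi$. Regularity makes the difference small near the horizon. Since $D$ is complex linear, it preserves wave front set conditions and linear equations, so unique continuation carries the information to the whole of $R$. A cyclic permutation argument then passes from one field to arbitrary products. It takes the place of the scattering theory used for this step in \cite{DM}.

Sect. 2 fixes the setting. Sect. 3 introduces $D$ and gives a criterion for \eqref{eq:BW}. We apply it to smooth and analytic states in Sect. 4 and to de Sitter space in Sect. 5. Sect. 6 contains the non-existence theorems, including the Kay--Lupo conjecture, and Sect. 7 is an outlook.

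\section{Stationary fields near a horizon}

\subsection{Real subspaces}\label{sect:real}

Let $\cH$ be a complex Hilbert space, with scalar product linear in the second entry, and let $H\subset\cH$ be a closed real subspace. Its {\bf symplectic complement} is
$$H'=\{\xi\in\cH:\ \Im\langle\eta,\xi\rangle=0\text{ for all }\eta\in H\}.$$
We write $E_H$ for the projection onto $H$ which is orthogonal for $\Re\langle\cdot,\cdot\rangle$. Thus $H'=\ker E_{iH}$. One calls $H$ {\bf standard} if $H+iH$ is dense and $H\cap iH=\{0\}$. In that case the closed operator $S_H:\xi+i\eta\mapsto\xi-i\eta$, $\xi,\eta\in H$, defines the {\bf modular operator} $\Delta_H=S_H^*S_H$.

We do not want to assume standardness, so we use the bounded operator
$$Q_H=\tfrac12(E_H+E_{iH})$$
of Rieffel and Van Daele \cite{RV}. It is complex linear and self-adjoint, it preserves $\overline{H+iH}$, and it is the identity on $H\cap iH$. If $H$ is standard, then $Q_H=(1+\Delta_H)^{-1}$.

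Suppose that a unitary group $U(t)=e^{itK}$ preserves $H$. Then it commutes with $Q_H$. Moreover, for bounded Borel functions $h$,
\begin{equation}\label{eq:calc}
h(-k)=\overline{h(k)}\quad\Longrightarrow\quad h(K)H\subset H,\qquad h(K)H'\subset H',
\end{equation}
because such an $h(K)$ lies in the strong closure of the real span of the $U(t)$. A {\bf window} is a spectral projection $P={\bf 1}_{[-k,k]}(K)$ with $k<\infty$. Windows preserve $H$ and $H'$.

\subsection{Bifurcate Killing horizons}

Let $M$ be a connected, time oriented Lorentzian manifold of dimension $d\geq2$, and let $\psi_t$ be a one-parameter group of isometries with generator $\chi$. A {\bf bifurcation surface} is a spacelike submanifold $S$ of codimension two, with coordinates $(u,v,y)$, $y\in S$, on a neighbourhood of it, such that
$$S=\{u=v=0\},\qquad \chi=\kappa(v\partial_v-u\partial_u),\qquad\kappa>0,$$
and $\partial_u,\partial_v$ are future directed null vectors on $S$. If a non-zero Killing field vanishes on a spacelike submanifold of codimension two, the normal exponential map provides such coordinates locally, cf. \cite{KW}. They are analytic if the spacetime is analytic, and we then choose them so. A small piece of the surface is sufficient for our general results.

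We fix open $\psi$-invariant sets $R$ and $L$ containing the points of the coordinate neighbourhood with $u<0<v$ and with $v<0<u$, respectively. In the examples they are the two exterior regions. Unless stated otherwise, \emph{we rescale the flow so that $\kappa=1$.}

\subsection{Fields and regular states}

We consider a Hilbert space $\cH$, a dense subspace $\cD$, a unit vector $\Omega\in\cD$ and a family of scalar fields, namely linear maps $\phi:C_c^\infty(M)\to\operatorname{End}\cD$. We put $\omega=\langle\Omega,\cdot\,\Omega\rangle$ and write $\cP(O)$ for the unital algebra generated by the fields smeared in $O$. We assume:
\begin{enumerate}
\item {\bf Hermiticity and continuity:} $\phi(f)$ is symmetric for real $f$, and $\phi_1(f_1)\cdots\phi_n(f_n)\Omega$ defines an $\cH$-valued distribution on $M^n$.
\item {\bf Stationarity:} a unitary group $U(t)=e^{itK}$ fixes $\Omega$, preserves $\cD$ and satisfies $U(t)\phi(f)U(-t)=\phi(f\circ\psi_{-t})$. We write $X(t)=U(t)XU(-t)$.
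\item {\bf Locality:} $\cP(R)$ commutes with $\cP(L)$.
\item {\bf Temperedness:} for smeared fields $A_1,\dots,A_n\in\cP(R)$ there is a constant $c$ with $\|A_1(t_1)\cdots A_n(t_n)\Omega\|\leq c\,e^{c(|t_1|+\dots+|t_n|)}$.
\end{enumerate}
Property 4 holds for quasifree states, and for tempered correlation functions on Minkowski or de Sitter space. It enters only through Theorem \ref{thm:crit}.

Let $H(O)$ be the closure of $\{X\Omega:X=X^*\in\cP(O)\}$ and let $\cH_R=\overline{\cP(R)\Omega}$. Then $U(t)$ preserves $H(R)$, and $H(L)\subset H(R)'$ by locality.

\begin{definition}
The state is {\bf thermal} if $H(R)$ is standard in $\cH_R$ and its modular operator is the restriction of $e^{-2\pi K}$ to $\cH_R$.
\end{definition}

This is \eqref{eq:BW}. It gives the KMS condition on $\cP(R)$: the function $\omega(XY(t))$ extends to the strip $0\leq\Im z\leq2\pi$ as $\langle e^{-i\bar zK/2}X^*\Omega,e^{izK/2}Y\Omega\rangle$, with value $\omega(Y(t)X)$ at $z=t+2\pi i$.

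Regularity concerns the $\cH$-valued distribution
$$\Phi(f)=\phi(f)\Omega .$$
Every statement about $\Phi$ is meant for each field of the family. The wave front set $\WF(\Phi)$ and, on an analytic spacetime, the analytic wave front set $\WFA(\Phi)\supset\WF(\Phi)$ are defined as in \cite[Ch.~8]{Ho}, with norms in place of absolute values. Let $V^*$ be the set of covectors which are non-negative on future directed causal vectors. The function $e^{ikx}$ is assigned the frequency $k$, so that $\WFA(\Phi)\subset V^*$ in a Minkowski vacuum.

\begin{definition}
The state is {\bf regular at $S$} if the part of $\WF(\Phi)$ over $S$ lies in $V^*$. It is {\bf analytic} if the spacetime is analytic and $\WFA(\Phi)\subset V^*$.
\end{definition}

Both are conditions on the two-point function, since $\|\Phi(f)\|^2=\omega(\phi(\bar f)\phi(f))$. They follow from the smooth and the analytic microlocal spectrum condition, respectively \cite{SVW}; see also \cite{SW}. A Klein--Gordon state which has the Hadamard form near $S$ is regular at $S$ \cite{Ra}.

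We use three facts about scalar distributions $w$, from \cite[Sects.~8.4, 8.5]{Ho}.
\begin{itemize}
\item[(F1)] Let $\WFA(w)\subset X\times\Gamma_0^\circ$, where $X\subset\RR^d$ is open and $\Gamma_0^\circ$ is the dual of an open convex cone $\Gamma_0$. Let $X_1\Subset X$ and let $\Gamma_1$ be an open convex cone with closure in $\Gamma_0\cup\{0\}$. Then on $X_1$, for some $\gamma>0$ and $N$, $w$ is the boundary value of a function which is holomorphic and $O(|q|^{-N})$ on $\{x+iq:x\in X_1,\ q\in\Gamma_1,\ |q|<\gamma\}$.
\item[(F2)] On a connected analytic manifold, if $\WFA(w)\cap-\WFA(w)=\emptyset$ and $w$ vanishes on a non-empty open set, then $w=0$.
\item[(F3)] If $w(s,z)$ vanishes for $s$ outside a compact interval and no covector in $\WFA(w)$ annihilates $\partial_s$, then $\int w(s,z)\,ds$ is analytic in $z$.
\end{itemize}

\section{A modularity criterion for the Killing flow}

From now on $H=H(R)$. We define the {\bf modular defect}
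$$D=Q_H-(1+e^{-2\pi K})^{-1}.$$
It is bounded, complex linear and self-adjoint, and it commutes with $U$. When $H$ is standard, $\ker D$ is the fixed space of the group $Z(t)=\Delta_H^{it}U(2\pi t)$ of \cite[Sect.~3]{Mo}. The next identity expresses $D$ through vectors localized in the opposite wedge.

\begin{proposition}\label{prop:id}
For $\xi\in H$, $\xi'\in H'$ and every window $P$,
\begin{equation}\label{eq:id}
2\cosh(\pi K)\,PD\xi=E_{iH}\big(e^{-\pi K}P\xi-P\xi'\big).
\end{equation}
In particular $\|PD\xi\|\leq\frac12\|e^{-\pi K}P\xi-P\xi'\|$.
\end{proposition}
\begin{proof}
Put $\alpha=\cosh(\pi K)P\xi$ and $\beta=\sinh(\pi K)P\xi$. By \eqref{eq:calc}, $\alpha\in H$ and $\beta\in iH$. We have
$$2Q_H\alpha=\alpha+E_{iH}\alpha,\qquad 2(1+e^{-2\pi K})^{-1}\alpha=e^{\pi K}P\xi=\alpha+\beta.$$
Hence $2D\alpha=E_{iH}(\alpha-\beta)=E_{iH}e^{-\pi K}P\xi$. Finally, $E_{iH}P\xi'=0$.
\end{proof}

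By a Gaussian we mean a function $G(t)=e^{-a(t-s)^2}$ with $a>0$ and $s\in\RR$.

\begin{proposition}\label{prop:kms}
For $\xi\in H$ the following are equivalent:
\begin{itemize}
\item[a.] $D\xi=0$;
\item[b.] $e^{-\pi K}P\xi\in H'$ for every window $P$;
\item[c.] for every $\eta\in H$ and every Gaussian $G$, the function $F(t)=\langle\eta,U(t)\xi\rangle$ satisfies
\begin{equation}\label{eq:kms}
\int G(t)\,\overline{F(t)}\,dt=\int G(t-2\pi i)\,F(t)\,dt .
\end{equation}
\end{itemize}
Vectors $\xi,\eta\in H\cap\ker D$ belong to the domain of $e^{-\pi K}$, and
\begin{equation}\label{eq:anti}
\langle e^{-\pi K}\eta,e^{-\pi K}\xi\rangle=\langle\xi,\eta\rangle .
\end{equation}
\end{proposition}
\begin{proof}
The equivalence of a and b follows from \eqref{eq:id} with $\xi'=0$. For $\eta\in H$ the function $F_P(z)=\langle\eta,e^{izK}P\xi\rangle$ is entire and bounded on horizontal strips. As $H$ is $U$-invariant, b holds if and only if all these functions are real on the line $\Im z=\pi$. By Schwarz reflection this means
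\begin{equation}\label{eq:refl}
F_P(t+2\pi i)=\overline{F_P(t)},\qquad t\in\RR .
\end{equation}
Shifting the contour shows that \eqref{eq:refl} is equivalent to \eqref{eq:kms} for $F_P$ and all $G$. Now $F_P$ is the function $F$ associated with $P\eta\in H$, and $F_P\to F$ uniformly on $\RR$ as $P\to1$. Thus b and c are equivalent.

At $t=0$, \eqref{eq:refl} reads $\langle e^{-\pi K}P\eta,e^{-\pi K}P\xi\rangle=\langle P\xi,\eta\rangle$. Taking $\eta=\xi$ gives the statement about the domain, and letting $P\to1$ gives \eqref{eq:anti}.
\end{proof}

We can now reduce thermality to a condition on single fields:
\begin{equation}\tag{M}\label{eq:M}
D\Phi(f)=0\qquad\text{for all }f\in C_c^\infty(R).
\end{equation}

\begin{theorem}\label{thm:crit}
The state is thermal if and only if \eqref{eq:M} holds.
\end{theorem}
\begin{proof}
If the state is thermal, then $D$ vanishes on $\cH_R$. Conversely, assume \eqref{eq:M}. We claim that for all $X,Y\in\cP(R)$ and all Gaussians $G$,
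\begin{equation}\label{eq:XY}
\int G(t)\,\omega(Y(t)X)\,dt=\int G(t-2\pi i)\,\omega(XY(t))\,dt .
\end{equation}
If $Y$ is a field smeared with a real function and $X=X^*$, this is Proposition \ref{prop:kms}. By linearity it then holds for every $X$.

Let $Y=A_1\cdots A_n$ be a product of such fields, and put $g_a(t)=(a/\pi)^{1/2}e^{-at^2}$. We move $A_1,\dots,A_n$ to the right, one after the other, by the case just proved. Temperedness justifies Fubini's theorem, and for $s\in\RR$ we obtain
\begin{multline*}
\int\prod_jg_a(t_j-s)\ \omega\big(A_1(t_1)\cdots A_n(t_n)X\big)\,d^nt\\
=\int\prod_jg_a(t_j-s-2\pi i)\ \omega\big(XA_1(t_1)\cdots A_n(t_n)\big)\,d^nt .
\end{multline*}
Integrate against $G(s)$, and on the right use
$$\int G(s)\prod_jg_a(t_j-s-2\pi i)\,ds=\int G(s-2\pi i)\prod_jg_a(t_j-s)\,ds .$$
The functions $g_a$ now have real arguments on both sides. As $a\to\infty$, dominated convergence gives \eqref{eq:XY}.

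For Hermitian $X,Y$, \eqref{eq:XY} is \eqref{eq:kms} with $\eta=X\Omega$ and $\xi=Y\Omega$. By continuity and Proposition \ref{prop:kms}, $D$ vanishes on $H$, hence on $\cH_R$. Thus $Q_H=(1+e^{-2\pi K})^{-1}$ on $\cH_R$. This operator has no non-zero fixed vector, so $H\cap iH=\{0\}$. Therefore $H$ is standard in $\cH_R$, with $\Delta_H=e^{-2\pi K}$.
\end{proof}

\begin{remark}
Suppose that $\cP(R)\Omega$ and $\cP(L)\Omega$ are dense, and that the closures of the Hermitian elements of $\cP(R)$ and $\cP(L)$ are affiliated with commuting von Neumann algebras $\cA(R)$ and $\cA(L)$. Then
$$H(R)\subset\overline{\cA(R)_{sa}\Omega}\subset H(L)'.$$
In a thermal state $H(L)$ is a cyclic subspace of $H(R)'$ invariant under the modular group, so $H(L)=H(R)'$ \cite{L}. The three subspaces coincide, and \eqref{eq:BW} holds for the Tomita--Takesaki modular operator of $(\cA(R),\Omega)$.
\end{remark}

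We shall also need the following form of the principle that thermality restricts the wave front set, cf. \cite{SaV,PSV}.

\begin{lemma}\label{lem:wf}
Assume \eqref{eq:M}. Then $k(\chi)\geq0$ for every covector $k$ in $\WF(\Phi)$ over $R$. On an analytic spacetime the same holds for $\WFA(\Phi)$.
\end{lemma}
\begin{proof}
We may work near a point of $R$ where $\chi\neq0$, in coordinates with $\chi=\partial_t$. By \eqref{eq:anti}, $e^{-\pi K}\Phi$ is again a distribution there. Put $\xi(g,k)=\int\Phi(x)g(x)e^{-ikx}dx$. Stationarity gives $(K-k_t)\xi(g,k)=i\xi(\partial_tg,k)$. For $k_t<0$ we split the spectrum of $K$ at $k_t/2$ and find
$$\|\xi(g,k)\|\leq(2/|k_t|)^n\,\|\xi(\partial_t^ng,k)\|+e^{-\pi|k_t|/2}\,\|e^{-\pi K}\xi(g,k)\| .$$
Both norms on the right are $O(|k|^m)$ with $m$ independent of $n$. This gives rapid decay in every cone $k_t\leq-\varepsilon|k|$.

In the analytic case we take for $g$ the usual cutoffs $g_n$ with $|\partial_t^n\partial^\beta g_n|\leq c_\beta(cn)^n$. The bound becomes $c'(c'n/|k|)^n|k|^m$ for $|k|\geq1$ in the same cone, which excludes this cone from $\WFA(\Phi)$.
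\end{proof}

\section{The smooth and the analytic case}

Fix a compact set $B\subset\{u<0<v\}\subset\RR^2$ with non-empty interior. For real $f\in C^\infty_c(\RR^2)$ supported in $B$, real $b\in C_c^\infty(S)$ and small $\lambda\neq0$, put
$$\xi_\lambda=\int\Phi(\lambda u,\lambda v,y)\,f(u,v)\,b(y)\,du\,dv\,dy .$$
For $\lambda>0$ we have $\xi_\lambda\in H$ and $\xi_{-\lambda}\in H(L)\subset H'$. In view of Proposition \ref{prop:id}, we want to compare $\xi_{-\lambda}$ with $e^{-\pi K}\xi_\lambda$. As in \cite{BW}, this is done by continuing the flow to rapidity $i\pi$. Wave front set conditions are not uniform near null directions, so we continue it only over the rectangle
$$\Pi=\{z:\ |\Re z|\leq1,\ 0\leq\Im z\leq\pi\}.$$

Choose an open convex cone $\Gamma\subset\RR^2$ containing $(1,1)$ and all vectors $(-e^{-t}u,e^tv)$ with $(u,v)\in B$ and $|t|\leq1$. We take it so that $\overline\Gamma\setminus\{0\}$ lies in the open positive quadrant. Call a Hilbert space valued distribution $\Psi$ near $0\in\RR^2$ {\bf $\gamma$-admissible of order $m$} if
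$$\Psi=(\partial_u+\partial_v)^m\Psi_1,$$
where $\Psi_1$ is continuous and bounded on $\{x+iq:|x|,|q|<\gamma,\ q\in\Gamma\cup\{0\}\}$ and holomorphic in the interior of this set.

\begin{lemma}\label{lem:rect}
For such a $\Psi$ and $0<\lambda<\lambda_0(\gamma,B)$ there is a function $F_\lambda$, continuous on $\Pi$ and holomorphic inside, with $\sup_\Pi\|F_\lambda\|=O(\lambda^{-m})$ and, for $|t|\leq1$,
\begin{align*}
F_\lambda(t)&=\int\Psi(\lambda e^{-t}u,\lambda e^tv)f(u,v)\,du\,dv,\\
F_\lambda(t+i\pi)&=\int\Psi(-\lambda e^{-t}u,-\lambda e^tv)f(u,v)\,du\,dv .
\end{align*}
\end{lemma}
\begin{proof}
For $z=t+i\theta\in\Pi$ and $(u,v)\in B$, the imaginary part of $(e^{-z}u,e^zv)$ is $\sin\theta\,(-e^{-t}u,e^tv)\in\Gamma\cup\{0\}$. We may therefore define
$$F_\lambda(z)=(-\lambda)^{-m}\int\Psi_1(\lambda e^{-z}u,\lambda e^zv)\,(e^z\partial_u+e^{-z}\partial_v)^mf(u,v)\,du\,dv .$$
The values on the two horizontal sides follow by integration by parts.
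\end{proof}

\begin{theorem}\label{thm:sm}
Let the state be regular at $S$. For all $f,b$ as above, every window $P$ and every $n$,
\begin{equation}\label{eq:flat}
\|e^{-\pi K}P\xi_\lambda-P\xi_{-\lambda}\|=O(\lambda^n),\qquad\|PD\xi_\lambda\|=O(\lambda^n)\qquad(\lambda\downarrow0).
\end{equation}
\end{theorem}
\begin{proof}
Let $\Psi(u,v)=\int\Phi(u,v,y)b(y)\,dy$. Choose a closed conic neighbourhood $\Sigma$ of the quadrant $\{k_u,k_v\geq0\}$ which lies, apart from the origin, in the interior of the dual cone of $\Gamma$. Over $S$, a covector $(k_u,k_v,0)$ outside the quadrant is negative on $\partial_u$ or on $\partial_v$, so it is not in $V^*$. By regularity and a partition of unity on the support of $b$, there is a cutoff $g$, equal to $1$ near the origin, such that $\widehat{g\Psi}$ decays rapidly outside $\Sigma$.

Thus $\Psi=\Psi_++\Psi_0$ near the origin, where $\Psi_0$ is smooth and $\widehat\Psi_+$ is the restriction of $\widehat{g\Psi}$ to $\Sigma\cap\{|k|\geq1\}$. For large $m$ the function $(k_u+k_v)^{-m}\widehat\Psi_+$ is integrable, so $\Psi_+$ is admissible of order $m$. It remains so if we add to it the Taylor polynomial of $\Psi_0$ of any degree $\nu$.

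Let $F_\lambda$ be given by Lemma \ref{lem:rect} for this sum. By stationarity, uniformly for $|t|\leq1$,
$$F_\lambda(t)=U(t)\xi_\lambda+O(\lambda^\nu),\qquad F_\lambda(t+i\pi)=U(t)\xi_{-\lambda}+O(\lambda^\nu).$$
The two holomorphic functions
$$PF_\lambda(z)-e^{izK}P\xi_\lambda,\qquad PF_\lambda(z)-e^{i(z-i\pi)K}P\xi_{-\lambda}$$
are $O(\lambda^{-m})$ on $\Pi$. They are $O(\lambda^\nu)$ on the lower and on the upper side, respectively. Let $\sigma>0$ be the harmonic measure of a horizontal side seen from the centre $i\pi/2$. By the two-constants theorem both functions are $O(\lambda^{\sigma\nu-m})$ at the centre. Subtracting, we get
$$\|e^{-\pi K/2}P\xi_\lambda-e^{\pi K/2}P\xi_{-\lambda}\|=O(\lambda^{\sigma\nu-m}).$$
The numbers $m$ and $\sigma$ do not depend on $\nu$, and $K$ is bounded on $P\cH$. This proves the first estimate. The second follows from Proposition \ref{prop:id}.
\end{proof}

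\begin{remark}\label{rmk:shell}
Smooth regularity alone cannot give \eqref{eq:M}. Let $\varphi$ be the massive free field on a Rindler wedge $R$, in the ground state of the boosts, which is a Hadamard state on $R$ \cite{SaV}. Let $h\neq0$ be a smooth real function with compact support in $(-\infty,0)$. Put $\phi=h(uv)\varphi$ on $R$ and $\phi=0$ on the rest of Minkowski space. Properties 1--4 hold and $\WF(\Phi)\subset V^*$ everywhere, but the temperature is zero. Some form of unique continuation from the horizon is therefore needed.
\end{remark}

For analytic states the errors in \eqref{eq:flat} disappear and unique continuation is automatic.

\begin{theorem}\label{thm:an}
If the state is analytic, then $D\Phi=0$ on $M$, and the state is thermal.
\end{theorem}
\begin{proof}
Fix $p\in S$, a window $P$ and $\eta\in P\cH$. The non-zero vectors of $\overline\Gamma\times\{0\}$ are future timelike at $p$. By (F1), the distribution $\langle\eta,\Phi\rangle$ is, near $p$, the boundary value of a holomorphic function from a cone containing $\Gamma\times\{0\}$. Let $b$ be supported in a small neighbourhood $S_\eta$ of $p$ in $S$. Integrating against $b(y)$ gives a holomorphic function $\Psi(x+iq)=O(|q|^{-N})$ of two variables, defined for small $x$ and small $q\in\Gamma$.

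Its boundary value is admissible. Indeed, for $m=N+1$ and small $\delta>0$ the function
$$\Psi_1(\zeta)=\frac{(-i)^m}{(m-1)!}\int_0^\delta s^{m-1}\,\Psi\big(\zeta+is(1,1)\big)\,ds$$
is bounded and continuous up to $q=0$. Integration by parts shows that $(\partial_u+\partial_v)^m\Psi_1-\Psi$ is holomorphic in a complex ball around the origin, and we remove this term by subtracting a holomorphic primitive from $\Psi_1$. The resulting radius $\gamma$ depends on $\eta$ but not on $b$.

The function $F_\lambda$ of Lemma \ref{lem:rect} agrees on the lower side of $\Pi$ with the entire function $\langle\eta,e^{izK}P\xi_\lambda\rangle$. Hence they agree on $\Pi$. Evaluating at $i\pi$ gives
\begin{equation}\label{eq:exact}
\langle\eta,\,e^{-\pi K}P\xi_\lambda-P\xi_{-\lambda}\rangle=0
\end{equation}
for $0<\lambda<\lambda_\eta$, all $f$ supported in $B$ and all $b$ supported in $S_\eta$.

Now let $\eta_0\in\cH$ be arbitrary. We apply \eqref{eq:exact} to $\eta=PE_{iH}\eta_0$ and to $\eta=PE_{iH}(i\eta_0)$. By \eqref{eq:id}, the real and imaginary parts of $\langle\eta_0,\cosh(\pi K)PD\xi_\lambda\rangle$ vanish for small $\lambda$ and for $b$ supported near $p$. The distribution
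$$w=\langle\eta_0,\cosh(\pi K)PD\,\Phi\rangle$$
therefore vanishes on a non-empty open set. Since $\cosh(\pi K)PD$ is bounded and complex linear, $\WFA(w)\subset V^*$. By (F2), $w=0$ on $M$. As $\eta_0$ and $P$ are arbitrary, $D\Phi=0$, and Theorem \ref{thm:crit} applies.
\end{proof}

\section{The de Sitter case}

On de Sitter space unique continuation follows from symmetry. We first treat a class of metrics which also includes the static spherical black holes. Suppose that $S$ is the sphere $S^{d-2}$, with round metric $d\sigma^2$, and that the spacetime metric has the {\bf Kruskal form}
\begin{equation}\label{eq:kr}
-a(uv)\,du\,dv+r(uv)^2d\sigma^2,
\end{equation}
with smooth positive $a$ and $r$, on a set containing a neighbourhood of $S$, the region
$$R_0=\{(u,v)=(-\rho e^{-t},\rho e^t):\ t\in\RR,\ 0<\rho<\rho_0\}\times S\subset R$$
and its image $jR_0\subset L$. Here $j(u,v,y)=(-u,-v,y)$ is an isometry commuting with the flow.

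\begin{proposition}\label{prop:ode}
Let the state be regular at $S$. Suppose that there is a self-adjoint operator $C$, whose spectral projections commute with $U(t)$, such that $\Phi(\Box f)=C\Phi(f)$ for all test functions $f$. Then, for every window $P$,
\begin{equation}\label{eq:j}
P\Phi(f\circ j)=e^{-\pi K}P\Phi(f),\qquad f\in C_c^\infty(R_0).
\end{equation}
In particular $D\Phi=0$ on $R_0$.
\end{proposition}
\begin{proof}
Let $E$ be the spectral projection of $C$ for a bounded interval. On $R_0$ consider
$$\Xi=EP\,(e^{-\pi K}\Phi-\Phi\circ j).$$
It satisfies $\partial_t\Xi=iK\Xi$ and $\Box\Xi=C\Xi$, and both $K$ and $C$ are bounded on $EP\cH$. With $\vartheta=\rho\partial_\rho$ we have
$$a\rho^2\Box=-\partial_t^2+r^{2-d}\vartheta\,r^{d-2}\vartheta+a\rho^2r^{-2}\Delta_{S^{d-2}} .$$
Let $b$ be a real spherical harmonic with eigenvalue $-\mu$. Then $\int\Xi\,b\,dy=e^{itK}w(\rho)$, where
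$$\vartheta^2w+(d-2)(\vartheta\log r)\,\vartheta w+\big(K^2-a\rho^2(\mu r^{-2}+C)\big)w=0 .$$
This is a linear ordinary differential equation with smooth, bounded operator valued coefficients, so $w$ is smooth. The pair $W=(w,\vartheta w)$ solves $\vartheta W=A(\rho)W$, where $\|A(\rho)\|\leq N$ for $\rho$ in some interval $(0,\rho_1]$.

Apply Theorem \ref{thm:sm} with $f\,du\,dv=c(t)h(\rho)\,dt\,d\rho/\rho$. If $c\geq0$ is concentrated close enough to $0$, the operator $\int c(t)e^{itK}dt$ is invertible on $P\cH$. Hence $\int w(\lambda\rho)h(\rho)\,d\rho/\rho=O(\lambda^n)$ for every $n$ and every test function $h$. Replacing $h$ by $\vartheta h$ gives the same estimate for $\vartheta w$, thus for $W$.

Choose $h\geq0$ with $\int h\,d\rho/\rho=1$, supported so close to $1$ that the differential equation implies $\|W(\lambda\rho)-W(\lambda)\|\leq\frac12\|W(\lambda)\|$ on its support, for all small $\lambda$. It follows that $W(\lambda)=O(\lambda^n)$. Gronwall's inequality gives
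$$\|W(\rho_1)\|\leq(\rho_1/\lambda)^N\|W(\lambda)\|\longrightarrow0\qquad(\lambda\downarrow0).$$
So $W=0$ on $(0,\rho_0)$. As $b$ and $E$ are arbitrary, \eqref{eq:j} follows. For real $f$ we have $\Phi(f\circ j)\in H'$, and Proposition \ref{prop:id} gives the last claim.
\end{proof}

Let $M=\{X\in\RR^{1+d}:-X_0^2+X_1^2+\dots+X_d^2=1\}$ be de Sitter space, $d\geq2$. We take for $\psi_t$ the boosts in the $(X_0,X_1)$-plane, for $R$ the static patch $\{X_1>|X_0|\}$, and $L=\{X_1<-|X_0|\}$.

\begin{theorem}\label{thm:dS}
Let the fields satisfy 1--4 and be covariant under a strongly continuous unitary representation of $\mathrm{SO}_0(1,d)$ which extends $U$ and fixes $\Omega$. The following are equivalent:
\begin{itemize}
\item[a.] the state is regular at $S$;
\item[b.] the state is thermal, at the Gibbons--Hawking temperature $1/2\pi$, in every static patch;
\item[c.] the state is analytic.
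\end{itemize}
\end{theorem}
\begin{proof}
(a $\Rightarrow$ b) The quadratic Casimir element is essentially self-adjoint on the smooth vectors, and the spectral projections of its closure $C$ commute with the representation \cite{NS}. Suitably normalized, it acts on functions on $M$ as $\Box$. The vectors $\Phi(f)$ are smooth, so covariance gives $\Phi(\Box f)=C\Phi(f)$, whatever the interaction.

The metric has the form \eqref{eq:kr} with
$$a=\frac4{(1-uv)^2},\qquad r=\frac{1+uv}{1-uv},\qquad\rho_0=1.$$
The set $R\setminus R_0$ is the central timelike geodesic of the patch, and $j$ extends to the isometry $(X_0,X_1)\mapsto(-X_0,-X_1)$. So the distribution $\Xi$ of the previous proof is defined on all of $R$. It is supported on this geodesic and solves $\Box\Xi=CE\,\Xi$. If it were non-zero, it would have locally a finite highest order of transversal derivatives of the delta function. The operator $\Box$ raises this order by exactly two, its symbol being definite on the conormal space, while the bounded operator $CE$ does not raise it. Hence $\Xi=0$ on $R$.

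Thus \eqref{eq:j} holds on $R$, and \eqref{eq:M} follows from Proposition \ref{prop:id}. By Theorem \ref{thm:crit} the state is thermal in $R$, and by covariance it is thermal in every static patch.

(b $\Rightarrow$ c) Every future directed unit timelike vector is the value of the Killing field of some static patch, namely the one centred on the geodesic it generates. Lemma \ref{lem:wf} gives $\WFA(\Phi)\subset V^*$.

(c $\Rightarrow$ a) This is clear.
\end{proof}

Thermality in every static patch is the stability condition postulated in \cite{BB}. Theorem \ref{thm:dS} derives it from a local property of the two-point function. That property cannot be omitted, as the $\alpha$-vacua of the free field show \cite{Al}.

\section{Spacetimes without regular stationary states}

The results of this section use only properties 1--3.

\subsection*{Schwarzschild--de Sitter spacetime}

Here a single static region $R$ lies between a black hole horizon and a cosmological horizon. We keep the Schwarzschild normalization of the flow, for which the surface gravities satisfy $\kappa_1\neq\kappa_2$. Let $M$ contain the Kruskal extensions of $R$ across both horizons, and assume locality across both.

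\begin{theorem}
If a stationary state on this spacetime is analytic, then $K\Phi=0$, and $\omega([\phi(f),X])=0$ for all $f\in C_c^\infty(R)$ and $X\in\cP(R)$.
\end{theorem}
\begin{proof}
We apply Theorem \ref{thm:an} at each horizon. The subspace $H=H(R)$ is the same in both cases, so
$$(1+e^{-2\pi K/\kappa_1})^{-1}\Phi=Q_H\Phi=(1+e^{-2\pi K/\kappa_2})^{-1}\Phi .$$
The two functions of $K$ agree only at $0$, so $K\Phi=0$. By Proposition \ref{prop:kms}\,b, $\Phi(f)\in H'$ for real $f$ supported in $R$, which is the second claim.
\end{proof}

\subsection*{Kerr spacetime}

For a rotating black hole the Killing field which generates the horizon is spacelike in part of the exterior. Pinamonti, Sanders and Verch \cite{PSV} showed that a KMS condition along a spacelike direction conflicts with the Hadamard singularity. For a general field we combine Theorem \ref{thm:an} with an argument related to Borchers' timelike tube theorem \cite{Bo}.

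\begin{theorem}
Let $M$ be strongly causal, $d\geq3$, and let the fields commute when their supports are causally disjoint. Suppose that the state is analytic and that $\chi$ is spacelike at $x\in R$. Then $\omega([\phi(f),\phi(g)])=0$ for all $f,g$ supported near $x$, and the two-point function is smooth near $(x,x)$.

In particular, on the Kruskal extension of a rotating subextremal Kerr exterior, a field whose two-point function is singular along the diagonal has no analytic state invariant under the horizon Killing flow.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:an} and Lemma \ref{lem:wf}, the part of $\WFA(\Phi)$ over $R$ lies in $\Lambda=\{k\in V^*:k(\chi)\geq0\}$. Add a small future timelike vector to $\chi(x)$. The result $e$ is still spacelike, and $k(e)>0$ for all non-zero $k\in\Lambda$ over $x$.

Choose analytic coordinates $(s,z)$, $z=(z_0,\dots,z_{d-2})$, centred and orthonormal at $x$, with $\partial_s$ parallel to $e$ and $\partial_{z_0}$ timelike. For small $\delta$, no non-zero covector of $\Lambda$ over the box $\{|s|<3\delta,\ |z|<\delta\}$ annihilates $\partial_s$. By strong causality we may also assume that, for causally related points of the box, the spatial coordinate distance is at most $\frac32$ times the difference of the $z_0$-coordinates.

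For real $g$ supported close enough to $x$, consider on the box
$$w(x')=\omega([\phi(x'),\phi(g)])=\overline{\langle\Phi(g),\Phi(x')\rangle}-\langle\Phi(g),\Phi(x')\rangle .$$
Then $\WFA(w)\subset\Lambda\cup-\Lambda$. By locality, $w$ vanishes for $|s|>2\delta$. It also vanishes for all $s$ when $z$ is near $z^*=(0,\delta/2,0,\dots,0)$; here we use $d\geq3$. By (F3), each moment $\int s^nw(s,z)\,ds$ is analytic on $|z|<\delta$. It vanishes near $z^*$, hence identically. So $w=0$ on the box, which is the first claim.

It follows that $\|\Phi(f)\|=\|\Phi(\bar f)\|$ for $f$ supported near $x$. Near $x$ the set $\WF(\Phi)$ is therefore invariant under $k\mapsto-k$. It lies in $V^*$, so it is empty there and $\Phi$ is smooth.
\end{proof}

\subsection*{A black hole in a box}

Let $M$ be the part of four-dimensional Kruskal spacetime to the left of a wall $r=r_b$ in the right exterior. Thus $R$ is the region between the horizon and the wall, while $L$ is the entire left exterior. Consider the Klein--Gordon field of mass $m\geq0$, with Dirichlet boundary conditions on the wall. Its commutator function is given on $L\times L$ by the ordinary Kruskal propagator $\mathcal E$, on $R\times R$ by the Dirichlet propagator $\mathcal E_b$, and it vanishes on $R\times L$.

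Kay and Lupo \cite{KL} conjectured that this field has no isometry invariant Hadamard state. The following statement does not depend on how the Hadamard condition is formulated at the wall.

\begin{theorem}
No state of this field which is invariant under the Killing flow has a distributional two-point function of Hadamard form near the bifurcation sphere.
\end{theorem}
\begin{proof}
Suppose that there is such a state. The quasifree state with the same two-point function satisfies 1--3 and is regular at $S$. Proposition \ref{prop:ode} applies with $C=m^2$ and $R_0=R$. By \eqref{eq:j} and \eqref{eq:anti}, for real $f,g\in C_c^\infty(R)$,
$$\langle\Phi(f\circ j),\Phi(g\circ j)\rangle=\langle\Phi(g),\Phi(f)\rangle .$$
Taking imaginary parts gives $\mathcal E(f\circ j,g\circ j)=-\mathcal E_b(f,g)$. The isometry $j$ of Kruskal spacetime reverses the time orientation, so the left side equals $-\mathcal E(f,g)$. Hence $\mathcal Ef=\mathcal E_bf$ on $R$. In particular, for every $f\in C_c^\infty(R)$, the solution $\mathcal Ef$ on the full right exterior vanishes on the cylinder $r=r_b$.

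Choose $f$ so that $\mathcal Ef$ is a non-zero spherically symmetric solution, with Cauchy data at $t=0$ compactly supported in $R$. In the region $r\geq r_b$ this solution has zero Cauchy data and zero boundary values, so it vanishes there by conservation of energy. In the tortoise coordinate $r_*$, the function $r\,\mathcal Ef$ solves an equation
$$\big(\partial_t^2-\partial_{r_*}^2+V(r_*)\big)(r\,\mathcal Ef)=0$$
on $\RR^2$. This equation is also hyperbolic with respect to $r_*$, so uniqueness for the Cauchy problem in that direction gives $\mathcal Ef=0$, a contradiction.
\end{proof}

\section{Outlook}

Our theorems identify the temperature of a regular stationary state. They do not construct such a state; for linear fields see \cite{Sa,Ge}. We also make no uniqueness claim, since an interacting theory may have several phases at the Hawking temperature.

For a general black hole and a state which is only smoothly regular, Theorems \ref{thm:crit} and \ref{thm:sm} reduce thermality to one question: whether the vanishing of $D\Phi$ to infinite order at the horizon forces it to vanish in $R$. We have shown that it does for de Sitter invariant states and for fields obeying the equation of Proposition \ref{prop:ode}, and that $D\Phi=0$ for analytic states. By Remark \ref{rmk:shell}, any further result must use more than properties 1--4. It would be interesting to know whether local covariance and the time slice property are sufficient. Fermi fields, which are not treated here, should require the twisted form of locality used in \cite{Mo}.

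\end{document}
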